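\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\proof}{{\bf Proof: }}
\newcommand{\remark}{{\bf Remark: }}
\newcommand{\examples}{{\bf Examples: }}
\newcommand{\hb}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\rv}{\operatorname{rv}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{\bf Quivers, lattices and composition algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an arbitrary quiver without loops, a complete system of linear equations is given for the composition algebra inside the Hall algebra of constructible functions. A function is shown to be generated by the simple representations if and only if its value on each representation over the field of Puiseux series is the Euler integral of its values on the reductions of all stable lattices. This yields a description of the root spaces of symmetric Kac-Moody algebras in terms of degenerations of indecomposables, and an analogue for all quivers without loops of the classification of matroid valuations. The underlying specialization formula holds for the flag varieties and Grassmannians of modules over any finite dimensional complex algebra.
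\end{abstract}

\parindent0pt
\parskip1ex

\section{Introduction}

The invariant constructible functions on the representation varieties of a quiver $Q$ form an algebra $H(Q)$ under convolution. If $Q$ has no loops, then by work of A. Schofield \cite{Sc} and G. Lusztig \cite{L1} the subalgebra $C(Q)$ generated by the simple representations, the composition algebra, is the enveloping algebra of the positive part of the Kac-Moody algebra of $Q$. It is spanned by the functions which assign to a representation the Euler characteristic of its variety of composition series of a given type. This realization raises the problem of deciding which functions belong to $C(Q)$ or, dually, of finding all linear relations between these Euler characteristics as the representation varies.

For Dynkin quivers there are no relations (see \cite{Ri}). For affine quivers the functions in the Lie algebra were determined by I. Frenkel, A. Malkin and M. Vybornov \cite{FMV} from the classification of the indecomposables. For wild quivers, the available description is microlocal: $C(Q)$ corresponds, by taking characteristic cycles, to the Lagrangian cycles in Lusztig's nilpotent variety (see \cite{KS} and L. Hennecart's paper \cite{He}). It does not exhibit relations between the values of a function in terms of representations, and no complete system of such relations seems to have been known. This paper provides one. We prove that $f$ belongs to $C(Q)$ if and only if
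$$f(X)=\int_{L}f(X_L)\,d\chi$$
for every representation $X$ over the field of Puiseux series. Here $L$ runs over the lattices stable under $X$, and $X_L$ is the complex representation obtained by reducing $L$ modulo the maximal ideal.

The closest earlier result comes from matroid theory. A degenerating configuration of vectors subdivides a matroid polytope (\cite{Ka}, \cite{Sp}), and H. Derksen and A. Fink \cite{DF} determined the functions of matroids which satisfy inclusion-exclusion for all subdivisions. Configurations of vectors are representations of a star-shaped quiver, and for them our equation reduces to the inclusion-exclusion relation. We therefore call its solutions valuative. For a general quiver there is no polytope and the reductions come in continuous families, so that the alternating sum has to be replaced by an integral.

This integral is constructed in section 2. It is a specialization of the integration theories of E. Hrushovski and D. Kazhdan \cite{HK} and of R. Cluckers and F. Loeser \cite{CL}. We include a proof, following their method, of the form of Fubini's theorem which we need.

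In section 3 we integrate over lattices and prove the specialization formula for varieties of flags of subrepresentations. The flag is fixed first, which turns compatibility with it into a system of linear inequalities on the lattice.

Section 4 shows that the conormal vectors to the support of a valuative function are nilpotent. The argument is modelled on the use of additive characters in the harmonic analysis of $p$-adic groups (\cite{MP}); the integral itself resembles the Euler-Poincar\'e sums over buildings in \cite{BKV}.

In section 5 the main theorem follows by a dimension count. We apply it to root spaces and conclude with two examples.

\section{Construction of the integral}\label{int}

Let $K=\bigcup_N\C((t^{1/N}))$ be the field of Puiseux series. It is algebraically closed, and it carries a valuation $v$ with value group $\Gamma=\Q$, henselian valuation ring $\cO$ and maximal ideal $\m$. Reduction modulo $\m$ is denoted by a bar. For $x\not=0$ let $\rv(x)\in\C\times\Gamma$ be the pair consisting of the leading coefficient and the valuation of $x$, and put $\rv(0)=(0,0)$. An open ball is a set $\{y\in K:v(y-c)>r\}$ with $c\in K$ and $r\in\Gamma$. Closed balls are defined by the weak inequality.

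A subset of $\C^a\times\Gamma^b$ is called elementary if it is a finite union of products $A\times P$, where $A$ is real semialgebraic and $P$ is a Boolean combination of rational affine half-spaces. A subset of $K^m\times\C^a\times\Gamma^b$ is called definable if it has the form
$$\{(x,z)\, :\, (\rv p_1(x),\ldots,\rv p_k(x),z)\in E\}$$
for polynomials $p_j$ over $K$ and an elementary set $E$. A {\it map} between definable sets is called definable if its graph is. A definable {\it function} is a finite $\Q$-linear combination of characteristic functions $1_A$ of definable sets. We use two known facts.

\begin{itemize}
\item[(QE)] Every set described by a first order formula, with parameters, in the field operations, the map $\rv$ and elementary sets is definable. This is the elimination of field quantifiers of Denef and Pas (\cite{Pa}; \cite{CL}, Theorem 2.1.1), combined with quantifier elimination for ${\bf R}$ and for the ordered group $\Q$.
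\item[(J)] For every definable map $c:K\rightarrow K$ there is a finite set $D\subset K$ with the following property. On each open ball $B$ disjoint from $D$, either $c$ is constant, or $c(B)$ is an open ball and $v(c(x)-c(x'))-v(x-x')$ is independent of $x\not=x'$ in $B$. This is the valuative Jacobian property (\cite{CHR}, Lemma 2.8.5). It applies since henselian valued fields of residue characteristic zero are $1$-h-minimal, and remain so when structure is added to the leading terms (\cite{CHR}, sections 6.2 and 4.1).
\end{itemize}

We integrate definable functions one variable at a time.

In a variable from $\C$ we integrate with respect to the Euler characteristic with compact supports. Such integrations preserve semialgebraically constructible functions and commute with each other (\cite{Sch}).

In a variable from $\Gamma$ we use the finitely additive measure $\chi$ which has value $1$ on points, $-1$ on bounded open intervals and $0$ on open half-lines. Thus $\chi=1$ on all non-empty closed intervals, bounded or not, whereas
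\begin{equation}\label{half}
\chi([a,b))=0=\chi((-\infty,b)).
\end{equation}
Integrating the characteristic function of a closed convex polyhedron in one variable gives the characteristic function of its projection. These functions span all elementary functions on $\Gamma^b$, so these integrations also commute with each other.

Any definable function can be written as $e(\rv p_1(x),\ldots,\rv p_k(x),z)$, where $e$ is a linear combination of functions $1_{A\times P}$. Hence the integrations in variables from $\C$ and $\Gamma$ preserve definability and all commute.

It remains to treat a variable from $K$. For a finite non-empty set $D\subset K$, put
$$\rho_D(y)=(\rv(y-c))_{c\in D}.$$
The fibres of $\rho_D$ are the points of $D$ and the maximal open balls disjoint from $D$. A definable function $\phi$ on $K$ factors as $\phi_D\circ\rho_D$ as soon as $D$ contains the roots of the non-zero polynomials occurring in its description.

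\begin{definition} The integral $\int_K\phi\,d\chi$ is the integral of $\phi_D$ over the elementary set $\rho_D(K)$.
\end{definition}

This does not depend on $D$. Indeed, if $D'=D\cup\{c\}$ with $c\not\in D$, then all fibres of the projection $\rho_{D'}(K)\rightarrow\rho_D(K)$ are points, except for the fibre over $\rho_D(c)$. That fibre is the union of a point and of a set $\C^*\times(r,\infty)$, so it has measure $1$ as well. Since $\chi(\C^*)=0$, we also see that points, open balls, closed balls and $K$ itself all have measure $1$.

\begin{proposition}\label{fubini} Integrating a definable function in any one of its variables gives a definable function of the other variables, and any two such integrations commute.
\end{proposition}

\proof Let $\phi(y,x,z)$ be definable, where $y\in K$, $x\in K^m$ and $z\in\C^a\times\Gamma^b$. The set $K$ has a definable total ordering: call an element positive if its leading coefficient is lexicographically positive in $\C={\bf R}^2$. We can therefore list the roots in $y$ of the polynomials describing $\phi$ by definable maps $c_1,\ldots,c_r:K^m\rightarrow K$, allowing repetitions and superfluous entries, and ignoring for each $x$ the polynomials which vanish identically in $y$. Put $\sigma(x,y)=(\rv(y-c_i(x)))_i$. By (QE) there is a definable function $\widetilde\phi$ with
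$$\phi(y,x,z)=\widetilde\phi(\sigma(x,y),x,z),$$
and with $\widetilde\phi(\zeta,x,z)=0$ if $\zeta\not\in\sigma(x,K)$. The integral of $\phi$ in $y$ equals the integral of $\widetilde\phi$ in $\zeta$. So it is definable, and since $\sigma$ does not involve $z$, integration in $y$ commutes with integration in the coordinates of $z$.

To interchange two variables from $K$, we fix all the others and consider a definable function $\phi(y,x)$ on $K^2$. Choose a finite non-empty set $D\subset K$ such that (J) holds for all $c_i$, and such that all maps $x\mapsto\rv(c_i(x)-c_j(x))$ and all functions $x\mapsto\widetilde\phi(\zeta,x)$ are constant on the fibres of $\rho_D$. This is possible because only finitely many polynomials in $x$ are involved. Then $\phi$ is constant on the fibres of
$$\rho(x,y)=(\rho_D(x),\sigma(x,y)).$$

We determine the fibre $Z$ of $\rho$ through a point $(x_0,y_0)$. Let $B$ be the fibre of $\rho_D$ through $x_0$. Choose $i$ with $v(y_0-c_i(x_0))$ maximal, and let $B'$ be the fibre of $\rv$ through $y_0-c_i(x_0)$. Each of $B$, $B'$ is a point or an open ball. In the sum
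$$y-c_j(x)=(y-c_i(x))+(c_i(x)-c_j(x))$$
no cancellation of leading terms occurs at $(x_0,y_0)$, by the choice of $i$. The leading terms of the two summands do not change as long as $x\in B$ and $y-c_i(x)\in B'$. Hence
$$Z=\{(x,y)\, :\, x\in B,\; y-c_i(x)\in B'\}.$$
Integrating $1_Z$ first in $y$ and then in $x$ gives $1$. By (J), the projection $c_i(B)+B'$ of $Z$ to the $y$-axis is a point or an open ball, and so is each non-empty fibre of this projection. Thus the other order of integration gives $1$, too.

Finally, write $\phi$ as the integral in $\zeta$ of the product of $\phi$ with the characteristic function of the graph $\{\rho(x,y)=\zeta\}$. By the first part of the proof, the integration in $\zeta$ may be performed last. So both iterated integrals of $\phi$ are equal to the integral of the induced function on $\rho(K^2)$. \hb

We can now write $\int_A\phi\,d\chi$ for any definable function on a definable set $A$, and we put $\chi(A)=\int_A1\,d\chi$. Applying the proposition to the graph of a map, we get:

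\begin{corollary}\label{fibres} If $\pi:A\rightarrow B$ is a definable map and $\phi$ is a definable function on $A$, then
$$\int_A\phi\,d\chi=\int_{b\in B}\Big(\int_{\pi^{-1}(b)}\phi\,d\chi\Big)\,d\chi.$$
In particular, the integral is invariant under definable bijections.
\end{corollary}

From now on, constructible means constructible in the Zariski topology. A constructible function $f$ on $\C^m$ extends to $K^m$ by reading the equations and inequations of its level sets over $K$. We denote the extension again by $f$.

\begin{lemma}\label{base} Let $Z\subset\C^m\times\C^N$ be constructible, and let $f(x)=\chi(Z_x)$ be the Euler characteristic of its fibre over $x\in\C^m$. Then $f(X)=\chi(Z(K)_X)$ for all $X\in K^m$.
\end{lemma}

\proof It suffices to see that extension to $K$ commutes with integration in one variable, so let $N=1$. The fibres are then finite or cofinite. By quantifier elimination for algebraically closed fields, the locus where the fibre (resp. its complement) has exactly $k$ points is given by the same constructible condition over $\C$ and over $K$. Over both fields such a fibre has measure $k$ (resp. $1-k$). \hb

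\section{Lattices and flags of subrepresentations}\label{flags}

Let $Q$ be a finite quiver with set of vertices $I$. In this section, loops are allowed. Fix $d\in{\bf N}I$, and put $V=\bigoplus_i\C^{d_i}$ and $n=\dim V$. The group $G_d=\prod_i{\rm GL}_{d_i}$ acts by conjugation on the space
$$R_d=\bigoplus_{\alpha:i\rightarrow j}{\rm Hom}(\C^{d_i},\C^{d_j})$$
of representations of dimension vector $d$. We denote by $H_d$ the space of $G_d$-invariant constructible functions $R_d\rightarrow\Q$. Bases of $V$ or of $V_K=V\otimes K$ are always ordered and consist of $I$-homogeneous vectors. A representation is called nilpotent if all sufficiently long paths act as zero; equivalently, all arrows act by strictly upper triangular matrices in some basis.

A lattice is an $\cO$-submodule of $V_K$ of the form $L=gL_0$, where $L_0=V\otimes\cO$ and $g\in G_d(K)$. Let $\cL\simeq G_d(K)/G_d(\cO)$ be the set of all lattices. A function on $\cL$ is called definable if its pull-back to $G_d(K)$ is. For a basis $b=(b_1,\ldots,b_n)$ of $V_K$, let $U_b\subset G_d(K)$ be the group of elements which are upper unitriangular in $b$, and define
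$$p_b:U_b\times\Gamma^n\rightarrow\cL,\qquad p_b(u,\mu)=\bigoplus_k\cO\,t^{\mu_k}ub_k.$$
The relation $p_b(u,\mu)=gL_0$ is definable, since $t^{\mu_k}$ may be replaced by any element of valuation $\mu_k$.

\begin{lemma}\label{chart} For a definable function $\phi$ on $\cL$, the number
$$\int_{\cL}\phi\,d\chi:=\int_{U_b\times\Gamma^n}\phi\circ p_b\,d\chi$$
does not depend on the basis $b$.
\end{lemma}

\proof Any invertible matrix over $K$ can be made upper triangular by column operations over the valuation ring $\cO$, so $p_b$ is surjective. We have $p_b(u,\mu)=p_b(u',\mu')$ if and only if $\mu=\mu'$ and the entries of $u^{-1}u'$ satisfy $v((u^{-1}u')_{kl})\geq\mu_k-\mu_l$. Thus each fibre of $p_b$ is in definable bijection with a product of closed balls, and has measure $1$.

Given a second basis $b'$, the fibre product of $p_b$ and $p_{b'}$ is a definable set, and all fibres of its two projections have measure $1$. By Corollary \ref{fibres}, both integrals equal the integral of $\phi$ over this fibre product. \hb

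Let $X\in R_d(K)$. The lattice $L=gL_0$ is called $X$-stable if $g^{-1}Xg\in R_d(\cO)$. In this case $L/\m L$ is a complex representation $X_L$, given by the point $\overline{g^{-1}Xg}$ of $R_d$. For $f\in H_d$ we put $f(X_L)=0$ if $L$ is not $X$-stable. With this convention, $f(X_L)$ is a definable function of $(X,L)$.

\begin{definition} A function $f\in H_d$ is called valuative if
$$f(X)=\int_{L\in\cL}f(X_L)\,d\chi\quad\mbox{ for all }X\in R_d(K).$$
\end{definition}

For a sequence ${\bf d}=(d^1,\ldots,d^\nu)$ in ${\bf N}I$ with sum $d$, let $\cF_{\bf d}$ be the variety of flags of graded subspaces
$$0=F_0\subset F_1\subset\ldots\subset F_\nu=V$$
such that $F_s/F_{s-1}$ has dimension vector $d^s$. Using echelon forms, we regard it as a constructible subset of an affine space. Let $\cF_{\bf d}(M)$ be the closed subvariety of flags consisting of subrepresentations of $M$, and define $\varphi_{\bf d}\in H_d$ by
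$$\varphi_{\bf d}(M)=\chi(\cF_{\bf d}(M)).$$
The varieties $\cF_{\bf d}(M)$ can be arbitrarily singular. But, as in \cite{L1} and (\cite{Re}, section 2), we can study the pairs $(M,F)$ by fixing $F$, and then the conditions on $M$ are linear. This leads to the main result of this section.

\begin{theorem}\label{spec} Let $X\in R_d(K)$, and let $\varepsilon(X)$ be the measure of the set of $X$-stable lattices. Then
$$\int_{L\in\cL}\varphi_{\bf d}(X_L)\,d\chi=\varepsilon(X)\,\varphi_{\bf d}(X).$$
If $X$ is nilpotent, then $\varepsilon(X)=1$.
\end{theorem}

\proof A flag $F\in\cF_{\bf d}(K)$ induces a flag $F_L$ of the same type in $L/\m L$, formed by the images of the $F_s\cap L$. After choosing a basis of $L$, the map $F\mapsto F_L$ is the reduction map $\cF_{\bf d}(K)=\cF_{\bf d}(\cO)\rightarrow\cF_{\bf d}(\C)$. Every point of $\cF_{\bf d}$ has a neighbourhood isomorphic to an affine space, so each fibre of this map is in definable bijection with a power of $\m$, and has measure $1$.

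Let $\theta(L,F)$ be $1$ if $L$ is $X$-stable and $F_L$ consists of subrepresentations of $X_L$, and $0$ otherwise. This is a definable function. By Corollary \ref{fibres}, its integral in $F$ is $\varphi_{\bf d}(X_L)$. Proposition \ref{fubini} gives
\begin{equation}\label{swap}
\int_{L\in\cL}\varphi_{\bf d}(X_L)\,d\chi=\int_{F\in\cF_{\bf d}(K)}\Big(\int_{L\in\cL}\theta(L,F)\,d\chi\Big)\,d\chi.
\end{equation}

Fix $F$. By Lemma \ref{chart} we may compute the inner integral in a basis $b$ adapted to $F$. Thus there is a non-decreasing sequence $h=(h_1,\ldots,h_n)$ of positive integers such that $F_s$ is spanned by the $b_k$ with $h_k\leq s$, and $U_b$ preserves $F$. For $u\in U_b$, let $(y^\alpha_{kl})$ be the matrix of $X_\alpha$ in the basis $(ub_k)$. Its matrix in the basis $(t^{\mu_k}ub_k)$ has entries $t^{\mu_l-\mu_k}y^\alpha_{kl}$. Hence $\theta(p_b(u,\mu),F)=1$ if and only if, for all $\alpha,k,l$ with $y^\alpha_{kl}\not=0$,
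\begin{equation}\label{ineq}
\begin{array}{ll}
v(y^\alpha_{kl})+\mu_l-\mu_k\geq 0&\mbox{ if }h_k\leq h_l,\\[.5ex]
v(y^\alpha_{kl})+\mu_l-\mu_k>0&\mbox{ if }h_k>h_l.
\end{array}
\end{equation}

If $F$ consists of subrepresentations of $X$, there are no conditions of the second kind. Then (\ref{ineq}) just says that the lattice is $X$-stable, and the inner integral is $\varepsilon(X)$.

Otherwise there is, for each $u$, at least one condition of the second kind. Restrict (\ref{ineq}) to a line $\{\mu+sh:s\in\Gamma\}$. The conditions with $h_k=h_l$ do not involve $s$, those with $h_k<h_l$ are weak lower bounds for $s$, and those with $h_k>h_l$ are strict upper bounds. So the set of solutions on the line is empty or is one of the intervals in (\ref{half}). Integrating first along these lines, we see that the inner integral is $0$.

Thus (\ref{swap}) equals $\varepsilon(X)$ times the measure of the set of flags of subrepresentations of $X$ of type ${\bf d}$. By Lemma \ref{base}, this measure is $\varphi_{\bf d}(X)$.

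Now assume that $X$ is nilpotent, and choose a basis $b$ in which all $X_\alpha$ are strictly upper triangular. For each $u\in U_b$ we then have $y^\alpha_{kl}=0$ unless $k<l$. So the $\mu$ for which $p_b(u,\mu)$ is $X$-stable form a closed convex polyhedron which contains every sufficiently rapidly increasing sequence. It has measure $1$, and therefore $\varepsilon(X)=\chi(U_b)=1$. \hb

For a word ${\bf i}=(i_1,\ldots,i_n)$ in $I$ with sum $d$, the function $\varphi_{\bf i}$ is defined by viewing the letters as dimension vectors.

\begin{corollary}\label{words} If $Q$ has no loops, then all functions $\varphi_{\bf i}$ are valuative.
\end{corollary}

\proof If $X$ has a flag of subrepresentations of type ${\bf i}$, then it is nilpotent, since there are no loops. If it has none, then $\varphi_{\bf i}(X)=0$. In both cases $\varepsilon(X)\varphi_{\bf i}(X)=\varphi_{\bf i}(X)$. \hb

\remark Modules over a finite dimensional basic algebra are nilpotent representations of its quiver. So the case $\nu=2$ of the theorem gives
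$$\chi({\rm Gr}_e(X))=\int_{L\in\cL}\chi({\rm Gr}_e(X_L))\,d\chi$$
for the Grassmannians of submodules over any such algebra. In particular, the cluster characters \cite{CC} of the representations of an acyclic quiver satisfy the same relation.

\section{Geometry of valuative functions}\label{geom}

From now on $Q$ has no loops. The trace form identifies $R_d^*$ with the space of representations of the opposite quiver, so that a pair $(x,\eta)\in R_d\times R_d^*$ is a representation of the double quiver. Lusztig's variety $\Lambda_d$ is the closed set of those pairs which are nilpotent and for which $\eta$ vanishes on the tangent space to the orbit of $x$. It has pure dimension $\dim R_d$ (\cite{L1}, Theorem 12.3).

Let $f\in H_d$ be a non-zero valuative function, and let $Z$ be an irreducible component of the closure of its support. It is $G_d$-stable, since $G_d$ is connected. Choose an open subset $\Omega\subset R_d$ such that $Z^\circ=Z\cap\Omega$ is non-empty and smooth, and such that $f=c\cdot 1_{Z^\circ}$ on $\Omega$ for a constant $c\not=0$.

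\begin{proposition}\label{filt} Let $x\in Z^\circ$, and let $\eta\in R_d^*$ vanish on $T_xZ$. Then there is a flag $0=W_0\subset\ldots\subset W_r=V$ of graded subspaces such that
$$xW_s\subset W_s\quad\mbox{ and }\quad\eta W_s\subset W_{s-1}\quad\mbox{ for }s=1,\ldots,r.$$
\end{proposition}

\proof For $a=0,1$ let $A_a$ be the set of all $\xi\in R_d(\cO)$ with $\overline{\eta(\xi)}=a$, and put $\psi=1_{A_0}-1_{A_1}$. We compute
$$J=\int_{\xi\in R_d(\cO)}f(x+t\xi)\,\psi(\xi)\,d\chi$$
in two ways.

The point $x+t\xi$ reduces to $x$, so it is a $K$-point of every Zariski open neighbourhood of $x$. Let $q_1,\ldots,q_m$ be polynomials which define $Z$ near $x$ and have independent differentials at $x$. Then $f(x+t\xi)$ equals $c$ if
\begin{equation}\label{hensel}
t^{-1}q_j(x+t\xi)=0\quad\mbox{ for }j=1,\ldots,m,
\end{equation}
and $0$ otherwise. The left hand sides are polynomials in $\xi$ over $\cO$, whose reductions are the linear forms $d_xq_j$. Write $R_d=T\oplus T'$ with $T=T_xZ$. By Hensel's lemma, for each $\tau\in T(\cO)$ there is exactly one $\tau'\in T'(\cO)$ such that $\xi=\tau+\tau'$ solves (\ref{hensel}), and $\overline{\tau'}=0$. All these solutions lie in $A_0$, since $\eta$ vanishes on $T$. Hence
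$$J=c\cdot\chi(T(\cO))=c\not=0.$$

On the other hand, $f$ is valuative, so Proposition \ref{fubini} gives
$$J=\int_{L\in\cL}J_L\,d\chi,\quad\mbox{ where }\quad J_L=\int_{\xi\in R_d(\cO)}f((x+t\xi)_L)\,\psi(\xi)\,d\chi.$$
Choose a lattice $L$ with $J_L\not=0$. By the theory of elementary divisors over the valuation ring $\cO$, there are a basis $b$ of $L_0$ and $\mu\in\Gamma^n$ such that $(t^{\mu_k}b_k)$ is a basis of $L$. Let $\gamma_1<\ldots<\gamma_r$ be the distinct values of the $\mu_k$, and let $W_s\subset V$ be the span of the $\overline{b_k}$ with $\mu_k\leq\gamma_s$.

Since $J_L\not=0$, the lattice $L$ is stable under some $x+t\xi$. The entries $y_{kl}^\alpha$ of this representation in the basis $b$ satisfy $v(y^\alpha_{kl})\geq\mu_k-\mu_l$, so they reduce to zero if $\mu_k>\mu_l$. This means that $x$ preserves the flag $W$.

Let $Y\subset R_d$ be the subspace of all representations preserving $W$. We claim that $\eta$ vanishes on $Y$. Otherwise choose $z\in Y$ with $\eta(z)=1$. Let $\zeta\in R_d(\cO)$ have the same matrices $(z^\alpha_{kl})$ in the basis $b$ as $z$ has in the basis $\overline{b}$, so that $\overline{\zeta}=z$. In our basis of $L$, the entries of $t\zeta$ are $t^{1+\mu_l-\mu_k}z^\alpha_{kl}$. They lie in $\m$, because $z^\alpha_{kl}=0$ unless $\mu_k\leq\mu_l$. Hence replacing $\xi$ by $\xi+\zeta$ affects neither the stability of $L$ under $x+t\xi$ nor the reduction $(x+t\xi)_L$. But this translation is a definable bijection from $A_0$ to $A_1$. So $J_L=0$, a contradiction.

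Under the trace form, the annihilator of $Y$ consists precisely of the representations of the opposite quiver which map each $W_s$ into $W_{s-1}$. \hb

\begin{proposition}\label{conormal} The closure of the conormal bundle of $Z^\circ$ is an irreducible component of $\Lambda_d$.
\end{proposition}

\proof First we show that each $x\in Z^\circ$ is nilpotent; this is automatic if $Q$ is acyclic. By Proposition \ref{filt}, we have $\eta(x)=0$ for every conormal vector $\eta$ at $x$, that is, $x\in T_xZ$. So the ideal of $Z$ is stable under the Euler derivation, and $Z$ is a cone. Thus $ax\in Z^\circ$ for all but finitely many $a\in\C$, which gives $f(t^{-1}x)=c\not=0$. Since $f$ is valuative, $t^{-1}x$ has a stable lattice. For every path $p$ of length $\ell\geq 1$ we get $t^{-\ell}\,{\rm tr}(x_p)\in\cO$, hence ${\rm tr}(x_p)=0$. The non-unital algebra spanned by these $x_p$ therefore consists of nilpotent matrices, and so it is nilpotent.

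Now let $\eta$ be a conormal vector at $x$. The flag $W$ of Proposition \ref{filt} consists of subrepresentations of $(x,\eta)$. On its subquotients $\eta$ acts as zero and $x$ acts nilpotently, so $(x,\eta)$ is nilpotent. Moreover, $\eta$ vanishes on the tangent space to the orbit of $x$, since $Z$ is $G_d$-stable. Thus the conormal bundle is contained in $\Lambda_d$. It is irreducible of dimension $\dim R_d=\dim\Lambda_d$. \hb

\begin{corollary}\label{bound} The dimension of the space of valuative functions in $H_d$ is at most the number of irreducible components of $\Lambda_d$.
\end{corollary}

\proof Consider the irreducible closed subvarieties $Z\subset R_d$ whose conormal variety is an irreducible component of $\Lambda_d$. Different $Z$ give different components. By Proposition \ref{conormal}, the linear map sending a valuative function to the tuple of its generic values on these $Z$ is injective. \hb

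\section{Relation to Kac-Moody algebras}\label{km}

The Hall algebra $H(Q)=\bigoplus_dH_d$ has the product
$$(f*g)(M)=\int_{N\subset M}f(M/N)\,g(N)\,d\chi,$$
where $N$ runs over the subrepresentations of $M$. Let $E_i$ be the characteristic function of the simple representation at the vertex $i$. The composition algebra $C(Q)=\bigoplus_dC_d$ is the subalgebra generated by the $E_i$. Since $E_{i_n}*\ldots*E_{i_1}=\varphi_{\bf i}$, the space $C_d$ is spanned by the functions $\varphi_{\bf i}$ for the words ${\bf i}$ with sum $d$.

Let $\n=\bigoplus_d\n_d$ be the positive part of the symmetric Kac-Moody algebra over $\Q$ attached to the graph underlying $Q$. We use the following two theorems.
\begin{enumerate}
\item Sending the Chevalley generators to the $E_i$ defines an isomorphism of graded algebras ${\mathcal U}(\n)\simeq C(Q)$ (\cite{Sc}; \cite{L1}, 10.20; see also \cite{He}).
\item The number of irreducible components of $\Lambda_d$ is $\dim{\mathcal U}(\n)_d$ (\cite{KS}; \cite{L2}).
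\end{enumerate}

\begin{theorem}\label{main} Let $Q$ be a finite quiver without loops. A function $f\in H_d$ belongs to the composition algebra if and only if
$$f(X)=\int_{L\in\cL}f(X_L)\,d\chi\quad\mbox{ for all }X\in R_d(K).$$
\end{theorem}

\proof By Corollary \ref{words}, the space of valuative functions contains $C_d$. By Corollary \ref{bound} and the two theorems above, its dimension is at most $\dim{\mathcal U}(\n)_d=\dim C_d$. \hb

\begin{corollary} For $d\not=0$, the root space $\n_d$ is the space of all valuative functions in $H_d$ which vanish on the decomposable representations. In particular, the multiplicity of $d$ as a root is the dimension of this space.
\end{corollary}

\proof Let $\C^*$ act on $M\oplus N$ by scaling the second summand. Passing to fixed points in $\cF_{\bf i}(M\oplus N)$ gives
$$\varphi_{\bf i}(M\oplus N)=\sum\varphi_{\bf i'}(M)\,\varphi_{\bf i''}(N),$$
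where the sum runs over the splittings of ${\bf i}$ into two complementary subwords of the appropriate weights. Thus $f(M\oplus N)=(\Delta f)(M,N)$ for all $f\in C(Q)$, where $\Delta$ is the comultiplication of ${\mathcal U}(\n)$. So $f\in C_d$ vanishes on the decomposables if and only if it is primitive, that is, if and only if $f\in\n_d$. Now apply the theorem. \hb

\remark A homothety class of lattices has measure $\chi(\Gamma)=1$. So if $X$ has, up to homothety, only finitely many stable lattices $L_1,\ldots,L_m$ with indecomposable reduction, then the relation for a root vector $f$ is just
$$f(X)=f(X_{L_1})+\ldots+f(X_{L_m}).$$

\examples Let $Q$ be the Kronecker quiver, let $d=(1,1)$, and take $X=(1,\lambda+t)$ with $\lambda\in\C$. Up to homothety, the stable lattices form a closed half-line. The reduction is $(1,\lambda)$ at its end point and $(0,0)$ on the open half-line, which has measure $0$. Thus the relation says that $f(1,\lambda)$ is the generic value of $f$. Together with the relation for $X=(t,1)$, it gives the familiar condition that $f$ be constant on the projective line of indecomposables.

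Next, let $Q$ have a sink $0$ and one arrow $j\rightarrow 0$ for each $j=1,\ldots,m$, and take $d_0=r$ and $d_j=1$ for $j\geq 1$. A representation is a configuration $(x_1,\ldots,x_m)$ of vectors in an $r$-dimensional space. Let $f\in H_d$ be supported on spanning configurations. Equivalently, $f$ is a torus invariant constructible function on the Grassmannian of $r$-dimensional quotients of $\C^m$.

If $X$ does not span, then none of its reductions does, and the relation is trivial. If $X$ spans and $L$ has components $t^{\mu_j}\cO$ at the sources, then by Nakayama's lemma the reduction is defined and spans if and only if the component of $L$ at the sink is $\sum_j\cO\,t^{\mu_j}x_j$. The reduction is then the initial configuration ${\rm in}_\mu X$, and the relation becomes
\begin{equation}\label{matroid}
f(X)=\int_{\mu\in\Gamma^m}f({\rm in}_\mu X)\,d\chi.
\end{equation}
This is the alternating sum over the interior faces of the subdivision of the matroid polytope induced by $X$ (\cite{Ka}, \cite{Sp}). For the four points $0,t,1,\infty$ on a projective line it reads
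$$f(X)=f(12|3|4)+f(1|2|34)-f(12|34),$$
where the blocks indicate the points which coincide.

In this example $\cF_{\bf i}(M)$ is a variety of complete flags in $\C^r$ subject to conditions $x_j\in F_{r_j}$. So $\varphi_{\bf i}$ depends only on the ranks of the nested sets $\{x_j:r_j\leq k\}$. Theorem \ref{main} therefore shows that every solution of (\ref{matroid}) is a linear combination of functions of the ranks along chains of subsets. For functions of matroids which respect all subdivisions, this is the theorem of Derksen and Fink \cite{DF}. Here only the subdivisions coming from configurations over $K$ are used, and the fact that $f$ depends only on the matroid is part of the conclusion.

\end{document}
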